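\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Mom}{\textsc{Moment}}
\newcommand{\Heavy}{\textsc{Heavy}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{Quantum Streaming Complexity of Frequency Moments:\\
A Quadratic Saving in Accuracy from the Second Pass}
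\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counting distinct elements, and more generally estimating a frequency moment $F_k$ to relative error $\eps$, is a basic task on data streams. Any classical algorithm with a constant number of passes needs $\Omega(1/\eps^2)$ bits for it, and any one-pass quantum algorithm needs as many qubits.

Montanaro, and then Hamoudi and Magniez, showed that quantum memory helps when the number of passes is large. Their algorithms save nothing with a constant number of passes, and the trade-off between space, passes and accuracy remained open.

We show that \emph{two} passes and $\tO(1/\eps)$ qubits suffice for every $k\le2$, including distinct elements. We then determine the whole trade-off on turnstile streams over $n$ items. For every number $p\ge2$ of passes, the optimal space is, up to polylogarithmic factors,
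\[
1+\frac1{\eps p}\quad\text{for } k\le2,\qquad\qquad
1+\frac{(\eps n)^{1-2/k}}{\eps p^2}+\frac{(\eps n)^{1/2-1/k}}{\eps p}\quad\text{for } k>2 .
\]
The method of the algorithm also solves Gap-Hamming with two messages of $O(\sqrt n\log n)$ qubits. The lower bound rests on a new cut-and-paste lemma for quantum information cost.
\end{abstract}

\section{Introduction}

A streaming algorithm reads its input sequentially, once or a few times, with a memory much smaller than the input. Since the work of Alon, Matias and Szegedy~\cite{ams}, frequency moments have been the main benchmark for this model. We study them on \emph{turnstile} streams, where items can be both inserted and deleted.

\begin{definition}[\Mom]
Fix constants $k\ge0$ and $c\ge3$. A stream is a sequence of at most $n^c$ updates $(i,\Delta)$, with $i\in[n]$ and $\Delta$ an integer such that $|\Delta|\le n^c$. Let $f_i$ be the sum of the updates to $i$, and let $F_k=\sum_{i:f_i\ne0}|f_i|^k$. For $1/n\le\eps\le1/4$, the problem $\Mom(k,\eps)$ is to output a number within $\eps F_k$ of $F_k$, with probability at least $2/3$.
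\end{definition}

The classical complexity is well understood. For $\eps\ge1/\sqrt n$, a $p$-pass algorithm needs $\Omega(1/(\eps^2p))$ bits~\cite{cr}, and it needs $\tilde\Omega(n^{1-2/k}/(\eps^{4/k}p))$ bits when $k>2$~\cite{wz}. For one pass, the bound $\Omega(1/\eps^2)$ also holds for qubits, by a reduction from the Index problem~\cite{jks,nay}.

Montanaro~\cite{mon} estimated $F_0$ and $F_2$ on insertion-only streams with polylogarithmically many qubits and $\tO(1/\eps)$ passes. He also proved that space $S$ requires $pS=\Omega(1/\eps)$. If one stops his algorithms after $p$ passes and averages independent copies, the space becomes $\tO(1/(\eps p)^2)$, which is the classical bound when $p$ is constant. For $k\ge3$ and constant $\eps$, Hamoudi and Magniez~\cite{hm} obtained $p^2S=\tO(n^{1-2/k})$ on turnstile streams.

These works leave two questions. Does quantum memory help with a constant number of passes? What is the optimal space for given $n$, $\eps$ and $p$? We answer both. Throughout, let
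\[
\Gamma=\begin{cases}1&\text{if }k\le2,\\ (\eps n)^{1-2/k}&\text{if }k>2,\end{cases}
\qquad\text{and}\qquad
S^*=\frac1\eps\Big(\frac{\Gamma}{p^2}+\frac{\sqrt\Gamma}{p}\Big).
\]
Hidden constants may depend on $k$ and $c$, and $\tO$ hides powers of $\log n$. We start with the lower bound (Section~\ref{sec:lb}), whose case $k\le2$ is Montanaro's.

\begin{theorem}\label{thm:lb}
For every $p\ge1$, a $p$-pass quantum streaming algorithm for $\Mom(k,\eps)$ uses $\Omega(S^*)$ qubits.
\end{theorem}

For the first term of $S^*$ we follow the scheme that Fran\c{c}ois and Magniez~\cite{fm} used for checking priority queues, and that goes back to~\cite{bjks}. One cuts the stream between players, isolates a single coordinate by a direct sum on a collapsing distribution, and concludes by cut-and-paste. The last step is the obstacle for quantum protocols. Our instances are instances of Gap-$\ell_\infty$ with gap $m$, for which Jain, Radhakrishnan and Sen~\cite{jrs} gave the bound $\Omega(n/(r^3m^{r+1}))$ for $r$ messages. For constant $\eps$ it says nothing once $p\ge k/2$. We prove $\Omega(n/(m^2r))$. A constant gap corresponds to set disjointness, for which this dependence on $r$ is due to Braverman et al.~\cite{bgkmt} up to logarithms, and to Yao and Zhou~\cite{yz} exactly. The second term of $S^*$ comes from a polynomial argument in the spirit of Razborov~\cite{raz}.

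Our main result (Section~\ref{sec:algo}) is that this bound is reached as soon as a second pass is allowed.

\begin{theorem}\label{thm:ub}
For every $p\ge2$, there is a $p$-pass quantum streaming algorithm for $\Mom(k,\eps)$ that uses $\tO(1+S^*)$ qubits. In particular, two passes suffice with $\tO(1/\eps)$ qubits for $k\le2$, and with $\tO(n^{1-2/k}/\eps^{2/k})$ qubits for $k>2$.
\end{theorem}

For every $k$, the dependence on $\eps$ with two passes is thus the square root of the classical one. As in~\cite{fm}, the algorithm keeps linear hash values of the stream and owes its saving to a second pass, but the mechanism is different. The first pass computes many hash values in superposition. The second erases them, and this lets their phases add up in one control register.

Running Grover operators in parallel on approximate eigenvectors was proposed by Braun et al.~\cite{bdhk}, and Oshio, Wada and Yamamoto~\cite{owy} obtained nearly optimal amplitude estimation in logarithmic depth. We bring the depth down to one call of the sampler and one call of its inverse. This also settles how many rounds are needed for the quantum speed-up of Gap-Hamming, the problem of deciding whether two $n$-bit strings are at distance at least $n/2+\sqrt n$ or at most $n/2-\sqrt n$.

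\begin{corollary}\label{cor:gh}
Gap-Hamming has a bounded-error quantum protocol with two messages of $O(\sqrt n\log n)$ qubits and no prior entanglement.
\end{corollary}

A single message requires $\Omega(n)$ qubits~\cite{jks,nay}, and classical protocols require $\Omega(n)$ bits with any number of messages~\cite{cr}. The standard protocol based on quantum counting~\cite{bcw,bhmt} has $\Theta(\sqrt n)$ messages.

Theorem~\ref{thm:ub} applies in particular to insertion-only streams. Our lower bound uses deletions, and we do not know whether it holds without them when $k>2$.

\section{Preliminaries}

\begin{definition}[Quantum streaming algorithm]
A $p$-pass quantum streaming algorithm with space $S$ has a memory of $S$ qubits, which also holds all its classical data. It reads the stream $p$ times. At each update it applies a quantum channel, which may depend on the update, its position and the pass. It may also apply channels before and after each pass. The output is obtained by a final measurement. Running time is not counted.
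\end{definition}

In a communication protocol, Alice holds $x$, Bob holds $y$, and they share a pure state $\psi^0$. They take turns applying an isometry that depends on their own input, and sending a register to the other player. All registers have finite dimension. Except in Corollary~\ref{cor:gh}, Bob answers. He measures $\{E_y,I-E_y\}$, and we write $\acc(x,y)$ for the probability of the first outcome.

Let $\psi^t_{xy}$ be the pure state while the $t$-th message $\M$ travels, and let $\A$ and $\B$ be the other registers of Alice and Bob. For $(X,Y)$ drawn from a distribution $\mu$ whose marginals have full support, let $\rho^t_x$ be the average state of $\A\M$ given $X=x$, and $\sigma^t_y$ the average state of $\M\B$ given $Y=y$. The \emph{information cost} of the protocol $\pi$ is
\[
\IC_\mu(\pi)=\sum_t\Exp\big[\h(\M|\A)_{\rho^t_X}+\h(\M|\B)_{\sigma^t_Y}\big].
\]
Here $\h$ is the von Neumann entropy in nats, and $\h(\M|\A)=\h(\A\M)-\h(\A)$. Up to normalization, this is Touchette's cost~\cite{tou} for classical inputs. We use that $|\h(\M|\A)|\le\ln\dim\M$, and that $\h(\M|\B)=-\h(\M|\A)$ when $\A\M\B$ is pure.

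Besides Hadamard's three-lines theorem, we need the following results.

\begin{proposition}[Degree bound~\cite{nw}]\label{prop:nw}
Let $1\le K\le H/2$ be integers. Suppose that a real polynomial maps $\{0,\dots,H\}$ into $[-0.4,1.4]$, is at most $0.4$ at $K-1$, and is at least $0.6$ at $K$. Then its degree is $\Omega(\sqrt{KH})$.
\end{proposition}

\begin{proposition}[Phase estimation~\cite{bhmt}]\label{prop:pe}
Measuring $J^{-1/2}\sum_{j=0}^{J-1}e^{\ii j\vartheta}\ket j$ in the Fourier basis gives $\vartheta$ modulo $2\pi$ to within $2\pi/J$, with probability at least $8/\pi^2$.
\end{proposition}

\begin{proposition}[Search~\cite{bbht}]\label{prop:search}
Suppose that a fraction $\sin^2\theta$ of a set is marked, and that $D\ge1/\sin2\theta$. Grover search with a uniformly random number of iterations in $\{0,\dots,D-1\}$ returns a marked element with probability at least $1/4$. All marked elements are equally likely.
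\end{proposition}

\begin{proposition}[Pseudorandom generator~\cite{nis}]\label{prop:nisan}
A seed of $O(\log^2n)$ bits suffices to fool, with error $1/\mathrm{poly}(n)$, all branching programs of width and length $\mathrm{poly}(n)$ that read their random bits once and in order.
\end{proposition}

\begin{proposition}[CountSketch~\cite{ccf}]\label{prop:cs}
Let $W\ge1$ and let $\gamma$ be a constant. There is a random linear sketch with $O(W\log n)$ integer counters and an $O(\log^2n)$-bit seed with the following property. For every $g\in\mathbb Z^n$, with probability $1-n^{-\gamma}$, it estimates all coordinates of $g$ to within $\|g'\|_2/(4\sqrt W)$, where $g'$ is $g$ without its $\lceil W\rceil$ largest coordinates in absolute value.
\end{proposition}

\section{Lower bound for $\Mom$}\label{sec:lb}

We first turn a streaming algorithm into a two-player protocol. We then bound the cost of that protocol in two ways, one for each term of $S^*$.

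\subsection{From streams to two players}

Let $m\ge3$ be odd.
\begin{quote}
$\Heavy(n,m,K)$
\begin{itemize}
\item Input: Alice has $x$ and Bob has $y$, both in $\{0,\dots,n^3\}^n$.
\item Promise: every $x_i-y_i$ is in $\{\pm1,\pm m\}$, and the number $w$ of indices with $|x_i-y_i|=m$ is $K-1$ or $K$.
\item Output: accept if and only if $w=K$, with error at most $1/3$.
\end{itemize}
\end{quote}

\begin{lemma}\label{lem:red}
Suppose that $m^k>4\eps n+1$ and $K\le1/(4\eps)$. A $p$-pass algorithm for $\Mom(k,\eps)$ with space $S$ gives a protocol for $\Heavy(n,m,K)$ with $2p-1$ messages of $S$ qubits.
\end{lemma}
\begin{proof}
The stream consists of the updates $(i,x_i)$ followed by the updates $(i,-y_i)$. Each player simulates one half, keeps the environments of the channels, and sends the memory to the other player. We have $F_k=n+w(m^k-1)$. The two possible values differ by $m^k-1$, whereas the two allowed errors add up to at most $2\eps n+2\eps K(m^k-1)<m^k-1$.
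\end{proof}

We can now derive the theorem from Lemmas~\ref{lem:rounds} and~\ref{lem:count} below.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
For $k\le2$ we repeat Montanaro's argument. Let $x,y$ be bit strings of length $\lfloor1/(3\eps)\rfloor$. On the stream above, $F_k$ is their Hamming distance, and rounding the estimate gives it exactly. This takes $\Omega(1/\eps)$ qubits of communication~\cite{hszz}, so $pS=\Omega(1/\eps)$.

For $k>2$, let $m$ be the least odd integer with $m^k>4\eps n+1$. Then $m=\Theta((\eps n)^{1/k})$, and $n/m^2=\Theta(\Gamma/\eps)$ tends to infinity with $n$. With $K=1$, Lemmas~\ref{lem:red} and~\ref{lem:rounds} give $p^2S=\Omega(n/m^2)=\Omega(\Gamma/\eps)$. With $K=\lfloor\min\{1/(4\eps),n/(8m^2)\}\rfloor=\Theta(1/\eps)$, Lemmas~\ref{lem:red} and~\ref{lem:count} give $pS=\Omega(\sqrt{nK}/m)=\Omega(\sqrt\Gamma/\eps)$.
\end{proof}

\subsection{Communication bounds for $\Heavy$}

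The first step is a direct sum. It is a form of the additivity in~\cite{tou}, and we prove it in Appendix~\ref{app:lb}.

\begin{lemma}\label{lem:ds}
Let $\mu$ be a distribution on $\mathcal X\times\mathcal Y$, and let $\Pi$ be a protocol on $\mathcal X^n\times\mathcal Y^n$ with $r$ messages and $C$ qubits in total. There is an $r$-message protocol $\pi$ on $\mathcal X\times\mathcal Y$ with $\IC_\mu(\pi)\le2C/n$. On input $(x,y)$, it runs $\Pi$ with $(x,y)$ in one coordinate and random pairs from the support of $\mu$ in the others.
\end{lemma}

The next lemma replaces the classical cut-and-paste property. The information cost only sees the support of $\mu$, but the second conclusion holds for \emph{all} pairs of inputs.

\begin{lemma}[Cut and paste]\label{lem:cp}
Let $\pi$ be an $r$-message protocol, $\mu$ an input distribution, and $\eta>0$. There are unit vectors $u_x,v_y$ and numbers $g(y)$ such that
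\[
\Exp_{\mu}\|u_X-v_Y\|^2\le\tfrac32\IC_\mu(\pi)+\eta,
\qquad\text{and}\qquad
|\acc(x,y)-g(y)|\le6\sqrt r\,\|u_x-v_y\|\quad\text{for all }x,y.
\]
\end{lemma}

We need two notions for the proof. A family $O=(O_{xy})$ of operators between bipartite spaces is \emph{one-way} if
\[
O_{xy}=\sum_ja_j\otimes b_j,\qquad \sum_ja_ja_j^*\le I,\qquad\sum_jb_j^*b_j\le I,
\]
where the $a_j$ act on Alice's side and depend only on $x$, and the $b_j$ act on Bob's side and depend only on $y$. For any vectors $\phi,\phi'$ we then have
\begin{equation}\label{eq:fact}
\langle\phi',O_{xy}\phi\rangle=\Big\langle\big((a_j^*\otimes I)\phi'\big)_j,\ \big((I\otimes b_j)\phi\big)_j\Big\rangle .
\end{equation}
The two vectors on the right have norms at most $\|\phi'\|$ and $\|\phi\|$. Maximizing over unit $\phi'$ gives
\begin{equation}\label{eq:ns}
\|O_{xy}\phi\|^2\le\sum_j\|(I\otimes b_j)\phi\|^2\le\|\phi\|^2 .
\end{equation}
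Local contractions are one-way, and so are products and averages of one-way families. Moving a register $\M$ from Bob to Alice is one-way: take $a_j=\ket j_\M$ and $b_j=\bra j_\M$. Moving it from Alice to Bob is $\dim\M$ times a one-way operator: take $a_j=\bra j_\M/\sqrt{\dim\M}$ and $b_j=\ket j_\M/\sqrt{\dim\M}$.

The \emph{doubled run} of $\pi$ performs all the steps that precede the measurement, and then their adjoints in reverse order. Each of the $r$ messages goes from Alice to Bob exactly once in this run. All other steps are one-way.

\begin{proof}[Proof of Lemma~\ref{lem:cp}]
We deform the $r$ transfers from Alice to Bob until they are one-way. The operator $R(1/2)$ below appears in the work of Lin, Kim and Hsieh~\cite{lkh}, and the use of interpolation is inspired by the recoverability bounds of Wilde~\cite{wil}.

\emph{Step 1: one message.} Fix $t$ and a small $\kappa>0$. Put $\rho_{\A\M}=\rho^t_x+\kappa I$ and $\sigma_{\M\B}=\sigma^t_y+\kappa I$, and let $\rho_\A,\sigma_\B$ be their partial traces over $\M$. On the strip $0\le\re z\le1/2$, define operators on $\A\M\B$ by
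\[
\alpha(z)=\rho_\A^{-z}\rho_{\A\M}^{z},\qquad\beta(z)=\sigma_{\M\B}^{z}\sigma_\B^{-z},\qquad
R(z)=\beta(z)\alpha(z),\qquad Q(z)=R(z)\,\frac{I+R(z)}2 .
\]
Suppose that $\re z=1/2$. Then $\Tr_\M\alpha\alpha^*=I_\A$ and $\Tr_\M\beta^*\beta=I_\B$. Taking $a_j=\bra j_\M\,\alpha$ and $b_j=\beta\,\ket j_\M$ shows that $R(z)$ is one-way, when $\M$ is given to Alice in its domain and to Bob in its range. Moving $\M$ back shows that it is also one-way when $\M$ stays with Alice. Hence $Q(z)$ is one-way as a map that takes $\M$ from Alice to Bob.

When $\re z=0$, the operator $R(z)$ is unitary. It is analytic and bounded on the strip, so $\|R(z)\|\le1$ and $\|Q(z)\|\le1$ on the whole strip by the three-lines theorem. Moreover $Q(0)=I$, and
\[
Q'(0)=\tfrac32\big(\ln\rho_{\A\M}-\ln\rho_\A+\ln\sigma_{\M\B}-\ln\sigma_\B\big).
\]

\emph{Step 2: the vectors.} In the doubled run, replace each transfer from Alice to Bob by the operator $Q_t(z)$ of that message. Call the resulting contraction $W_{xy}(z)$, and let $G(z)=\Exp_\mu\langle\psi^0,W_{XY}(z)\psi^0\rangle$. Then $|G|\le1$ and $G(0)=1$. The steps of $\pi$ are isometries, so the product rule gives
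\[
G'(0)=\sum_t\Exp_\mu\langle\psi^t_{XY},Q_t'(0)\psi^t_{XY}\rangle,
\]
whichever half of the run contains $Q_t$. This tends to $-\frac32\IC_\mu(\pi)$ as $\kappa\to0$.

Let $\lambda$ be the supremum of $\re G$ on the line $\re z=1/2$. The three-lines theorem applied to $e^G$ gives $\re G(\theta)\le(1-2\theta)+2\theta\lambda$ for $0<\theta<1/2$. Letting $\theta\to0$, we get $2(1-\lambda)\le-G'(0)$. We can therefore fix $\kappa$, and $z$ with $\re z=1/2$, so that
\[
2-2\re G(z)\le\tfrac32\IC_\mu(\pi)+\eta .
\]
The family $W(z)$ is one-way. By~\eqref{eq:fact}, $\langle\psi^0,W_{xy}(z)\psi^0\rangle=\langle u_x,v_y\rangle$ for some vectors of norm at most $1$. We make them unit vectors by adding one new coordinate for the $u_x$ and another for the $v_y$. As $\|u_x-v_y\|^2=2-2\re\langle u_x,v_y\rangle$, the first conclusion follows.

\emph{Step 3: an arbitrary pair.} Fix any $x,y$, and let $d=\|u_x-v_y\|$. Let $\phi_t$ be the vector to which $Q_t$ is applied in the modified run, and let $\ell_t=\|\phi_t\|^2-\|Q_t\phi_t\|^2$. All steps are contractions, so
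\[
\sum_t\ell_t\le1-\|W_{xy}(z)\psi^0\|^2\le1-|\langle u_x,v_y\rangle|^2\le d^2 .
\]
The parallelogram law and $\|R_t\|\le1$ give
\[
\big\|\tfrac12(I-R_t)\phi_t\big\|^2\le\|\phi_t\|^2-\big\|\tfrac12(I+R_t)\phi_t\big\|^2\le\ell_t .
\]
Since $I-Q_t=(2I+R_t)(I-R_t)/2$, we obtain $\|(I-Q_t)\phi_t\|\le3\sqrt{\ell_t}$.

Let $\psi$ be the true final state of $\pi$, and let $\phi$ be the vector after the first half of the modified run. Restoring the transfers one at a time, from last to first, yields
\[
\|\psi-\phi\|\le3\sum_t\sqrt{\ell_t}\le3\sqrt r\,d .
\]
The first half of the modified run is a one-way family $\sum_ja_j\otimes b_j$. Define
\[
g(y)=\sum_j\|(I\otimes E_y^{1/2}b_j)\psi^0\|^2,
\]
which does not depend on $x$. By~\eqref{eq:ns}, we have $\langle\phi,E_y\phi\rangle\le g(y)$ and $\langle\phi,(I-E_y)\phi\rangle\le1-g(y)$. Replacing $\phi$ by $\psi$ changes each left side by at most $2\|\psi-\phi\|\le6\sqrt r\,d$. This is the second conclusion.
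\end{proof}

We combine the two lemmas along a path, as in the classical argument of~\cite{bjks}.

\begin{lemma}\label{lem:rounds}
An $r$-message protocol for $\Heavy(n,m,1)$ sends $C\ge n/(3888\,m^2r)$ qubits.
\end{lemma}
\begin{proof}
Let $\mathcal X=\{1,3,\dots,m\}$ and $\mathcal Y=\{0,2,\dots,m-1\}$. Let $\mu$ be uniform on the $m$ pairs with $|x-y|=1$. This distribution is collapsing: none of its pairs contributes to $w$. Hence the protocol $\pi$ of Lemma~\ref{lem:ds} has $\acc(m,0)\ge2/3$ and $\acc(1,0)\le1/3$.

Apply Lemma~\ref{lem:cp} to $\pi$. The support of $\mu$ is the path $0,1,\dots,m$. By the triangle inequality, both $\|u_m-v_0\|$ and $\|u_1-v_0\|$ are at most $m\Exp_\mu\|u_X-v_Y\|$. Comparing both acceptance probabilities with $g(0)$ gives
\[
\tfrac13\le12\sqrt r\,m\sqrt{3C/n+\eta}.
\]
We conclude by letting $\eta\to0$.
\end{proof}

The second bound holds for any number of messages (proof in Appendix~\ref{app:lb}).

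\begin{lemma}\label{lem:count}
If $1\le K\le n/(8m^2)$, a protocol for $\Heavy(n,m,K)$ sends $\Omega(\sqrt{nK}/m)$ qubits.
\end{lemma}

\section{Streaming algorithm for $\Mom$}\label{sec:algo}

Fix a power of two $q$ that is a large enough polynomial in $n$. A \emph{linear pass} is a unitary of the form
\[
\ket a\ket z\mapsto\ket a\Big|z+\sum_if_i\,v(a,i)\Big\rangle,
\]
where $z$ and $v(a,i)$ are vectors over $\mathbb Z_q$. It takes one pass, since we can add $\Delta\,v(a,i)$ at each update $(i,\Delta)$, in any order. Inverses, controlled versions and tensor products of linear passes are linear passes. This reversibility was exploited in~\cite{hm}.

A \emph{linear circuit} of depth $D$ and width $w$ starts with $w$ qubits in state $\ket0$. It applies $D$ linear passes, interleaved with unitaries that do not depend on the stream. Its output is a function of the final measurement in the standard basis. Random seeds are prepared in superposition and count in the width.

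\subsection{Two-pass estimation of a mean}

Averaging $s$ samples gives an error of order $1/\sqrt s$. The case $D=T=1$ of the next lemma shows that a second pass improves this to $1/s$.

\begin{lemma}\label{lem:mean}
Suppose that a linear circuit of depth $D$ and width $w$ outputs $Y\in[0,1]$. For all integers $s,T\ge1$, there is an algorithm with $2DT$ passes and $O(sw+\log(sT))$ qubits that finds $\Exp Y$ to within $2\pi/(sT)$, with probability at least $2/3$.
\end{lemma}
\begin{proof}
Let $a=\Exp Y$. The algorithm is as follows.
\begin{enumerate}
\item During the first $D$ passes, run $2001s$ copies of the circuit. Measure $2000s$ of them, and let $\hat a$ be their average output.
\item Add a flag qubit to each of the other $s$ copies. Rotate it, controlled on the copy, so that it equals $1$ with probability $(1+Y-\hat a)/2$. Let $U$ denote the circuit followed by this rotation. Then multiply by $-\ii$ the part of each copy where the flag is $1$.
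\item Prepare a control register in the uniform superposition of $j\in\{0,\dots,sT-1\}$.
\item Let $P$ flip the sign when the flag is $1$, and let $G=U(2\ket0\bra0-I)U^*P$. For $t=1,\dots,T$, and in parallel for all copies $b\in[s]$, apply $G$ to copy $b$ if $(t-1)s+b\le j$.
\item Measure the control register in the Fourier basis, obtaining an angle $\vartheta$. Output $\hat a-\cos\vartheta$.
\end{enumerate}
In Step 4, only the two reflections need to be controlled, since $UU^*=I$. The last application of $U$ then acts on the copies alone. It does not affect Step 5, so we omit it. The number of passes is $D+(2T-1)D=2DT$.

By Chebyshev's inequality, $|a-\hat a|\le1/(20\sqrt s)$ with probability at least $19/20$. Fix such an $\hat a$. Write $U\ket0=\cos\theta\,\ket{e_0}+\sin\theta\,\ket{e_1}$, where $0\le\theta\le\pi/2$ and $\ket{e_0},\ket{e_1}$ are unit vectors with flags $0$ and $1$. Then $\sin^2\theta=(1+a-\hat a)/2$, that is, $a=\hat a-\cos2\theta$. Setting $\theta=\pi/4+\zeta$, we get $|\sin\zeta|\le|\sin2\zeta|=|a-\hat a|$.

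The operator $G$ rotates the plane of $\ket{e_0},\ket{e_1}$ by $2\theta$. Hence $\ket e=(\ket{e_0}-\ii\ket{e_1})/\sqrt2$ is an eigenvector with eigenvalue $e^{2\ii\theta}$. After Step 2, each copy is in the state $\cos\theta\,\ket{e_0}-\ii\sin\theta\,\ket{e_1}$, whose inner product with $\ket e$ is $\cos\zeta$. The trace distance between the $s$ copies and $\ket e^{\otimes s}$ is therefore
\[
\sqrt{1-\cos^{2s}\zeta}\le\sqrt s\,|\sin\zeta|\le1/20 .
\]
Step 4 applies $G$ exactly $j$ times in total, so it multiplies $\ket j\ket e^{\otimes s}$ by $e^{2\ii j\theta}$. By Proposition~\ref{prop:pe}, the output is within $2\pi/(sT)$ of $a$ with probability at least $8/\pi^2-2/20>2/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gh}]
Let $f=x-y$. A circuit of depth $1$ and width $O(\log n)$ picks a random $i$, computes $f_i$, and outputs $1$ if $f_i\ne0$ and $0$ otherwise. Lemma~\ref{lem:mean} with $T=1$ and $s=\lceil7\sqrt n\rceil$ gives the Hamming distance with error less than $\sqrt n$. Alice starts the first pass and Bob finishes it. The second pass is run in the reverse direction, so Bob starts it and Alice finishes it and answers.
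\end{proof}

\subsection{Two-pass algorithm for $\Mom$}

We split the frequencies into levels, as Indyk and Woodruff do~\cite{iw}, but with smooth boundaries. Let $\tau$ range over $\frac12,1,2,4,\dots$. Fix a smooth even function $\chi:\mathbb R\to[0,1]$, supported on $1\le|x|\le4$, such that $\sum_\tau\chi(x/\tau)=1$ whenever $|x|\ge1$. The function $\varphi(x)=|x/4|^k\chi(x)$ is smooth, takes values in $[0,1]$, and satisfies
\[
F_k=\sum_\tau(4\tau)^k\,\Phi_\tau,\qquad\text{where}\quad\Phi_\tau=\sum_i\varphi(f_i/\tau).
\]
Only the first $L=O(\log n)$ levels can contribute. Let $\delta=\eps/(8\cdot4^kL)$.

At level $\tau$, we call $i$ \emph{large} if $|f_i|\ge\tau$, and we give it the \emph{weight} $\min\{1,f_i^2/\tau^2\}$. Only large items contribute to $\Phi_\tau$. A number $K$ is \emph{valid} if there are at most $K$ large items and the total weight is at most $K\Gamma$. The next two facts are proved in Appendix~\ref{app:algo}.

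\begin{fact}\label{fact:valid}
If $Z\ge F_k$, then $K=\max\{Z/\tau^k,1/\eps\}$ is valid.
\end{fact}

\begin{fact}\label{fact:list}
Consider a given set of items of total weight at most $W\ge1$. Two linear passes on $\tO(W)$ bits list all its large items with their exact frequencies. The computation is classical. It fails with probability at most $n^{-\gamma}$ over its seed, for any desired constant $\gamma$.
\end{fact}

Theorem~\ref{thm:ub} reduces to the following statement about one level.

\begin{lemma}\label{lem:level}
Let $p\ge2$ and $1/\eps\le K\le\mathrm{poly}(n)$. There is a $p$-pass algorithm with $\tO(1+S^*)$ qubits that, if $K$ is valid, finds $\Phi_\tau$ to within $\delta K$ with probability at least $2/3$. When $K=1/\eps$, the error can be made $n^{-\gamma}$ for any constant $\gamma$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Let $Z$ range over $1,2,4,\dots$, until it exceeds the largest possible value of $F_k$. For all $Z$ and $\tau$ in parallel, run $O(\log n)$ copies of Lemma~\ref{lem:level} with the $K$ of Fact~\ref{fact:valid}, and take medians. Summing over the levels gives an estimate $\hat F(Z)$.

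Suppose that $Z\ge F_k$. A level with $K=Z/\tau^k$ contributes an error of at most $(4\tau)^k\delta K=\eps Z/(8L)$. So does a level with $K=1/\eps$, if $\gamma$ is large enough. Hence, with probability at least $2/3$, we have $|\hat F(Z)-F_k|\le\eps Z/8$ for all $Z\ge F_k$.

We output $\hat F(Z)$ for the largest $Z$ that passes the test $\hat F(Z)\ge Z/4$, and we output $0$ if there is none. If $F_k=0$, no $Z$ passes. Otherwise $F_k\ge1$, and the value of $Z$ in $[F_k,2F_k)$ passes. So the selected $Z$ is at least $F_k$, and $F_k\ge Z/4-Z/8$. The error is at most $\eps Z/8\le\eps F_k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level} for $2\le p<8$]
Here $S^*=\Theta(\Gamma/\eps)$, and we use two passes. If $K=1/\eps$, we apply Fact~\ref{fact:list} to all the items with $W=\Gamma/\eps$, and compute $\Phi_\tau$ from the list.

Otherwise we express $\Phi_\tau$ through the means of two one-pass sketches. We use Fourier expansions and compound Poisson coefficients, ideas that appear in~\cite{pw,wang}. Write $\varphi(x)=\int\hat\varphi(\xi)\cos(\xi x)\,d\xi$, where $\hat\varphi$ is real, even and rapidly decreasing. Let $\hat\varphi_+$ and $\hat\varphi_-$ be its positive and negative parts. Since $\varphi(0)=0$,
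\[
\varphi=\Psi_--\Psi_+,\qquad\text{where}\quad\Psi_\pm(x)=\int\hat\varphi_\pm(\xi)(1-\cos\xi x)\,d\xi=O(\min\{1,x^2\}).
\]
Put $\lambda_\pm=\frac1{K\Gamma}\sum_i\Psi_\pm(f_i/\tau)$. Then $\Phi_\tau=K\Gamma(\lambda_--\lambda_+)$, and validity gives $0\le\lambda_\pm=O(1)$. It is enough to find each $\lambda_\pm$ to within $\delta/(2\Gamma)$.

Fix a sign. Independently for each $i$, let $\tau a_i$ be the sum of the points of a Poisson process on $\mathbb R$ with intensity $\hat\varphi_\pm/(K\Gamma)$. Then $\Exp e^{\ii a_ix}=\exp(-\Psi_\pm(x/\tau)/(K\Gamma))$, and so
\[
Y=\frac12+\frac12\cos\Big(\sum_ia_if_i\Big)\qquad\text{has mean}\qquad\frac{1+e^{-\lambda_\pm}}2 .
\]
Reduce each $a_i$ modulo $2\pi$, round it to a multiple of $2\pi/q$, and sample the rounded value approximately from $O(\log n)$ bits. For fixed $f$, the sum is now computed by a read-once branching program of polynomial size. As in~\cite{ind}, we may therefore take the bits from Proposition~\ref{prop:nisan}. With enough precision, these changes move $\Exp Y$ by at most $n^{-3}$. This is $o(\delta/\Gamma)$, because $\Gamma/\eps\le n$.

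We have obtained a linear circuit of depth $1$ and width $O(\log^2n)$. Apply Lemma~\ref{lem:mean} with $T=1$ and with $s$ a large constant times $\Gamma/\delta$. Since $\lambda_\pm=O(1)$, taking a logarithm gives $\lambda_\pm$ to within $\delta/(2\Gamma)$. A median of constantly many parallel runs makes both signs succeed together with probability $2/3$. The space is $\tO(\Gamma/\eps)$.
\end{proof}

\subsection{Generalization to more passes}

Increasing $T$ in the previous proof would only give space $\tO(\Gamma/(\eps p))$. To reach $S^*$, we spend the additional passes first on searching for large items.

Let $K'$ and $\Gamma'$ be $K$ and $\Gamma$ rounded up to powers of $4$. Draw a $t$-wise independent hash function $[n]\to[K']\times[\Gamma']$, where $t$ is a large constant times $\log n$. It splits the items into $K'$ \emph{blocks}, each made of $\Gamma'$ \emph{cells}. The \emph{value} of a block is the sum of $\varphi(f_i/\tau)$ over its items. The next lemma is proved in Appendix~\ref{app:algo}.

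\begin{lemma}\label{lem:block}
Let $D\le\sqrt{\Gamma'}$ be a power of two. There is a linear circuit of depth at most $4D$ and width $\tO(\Gamma/D^2)$ that takes the hash function and the index of a block. If $K$ is valid then, for each index, the value of the block is at most $t$ and the circuit outputs it, except with probability $O(n^{-4})$ over the hash function and the circuit.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:level} for $p\ge8$]
We may assume $p\le n$, since $S^*\le2$ when $p=n$. Let $D$ be the largest power of two that is at most $\min\{p/8,\sqrt{\Gamma'}\}$. Set
\[
T=\lfloor p/(8D)\rfloor\qquad\text{and}\qquad s=\lceil16\pi t/(\delta T)\rceil .
\]

If $K=1/\eps$, there are $K'\le sT$ blocks. Draw one hash function and evaluate all the blocks, in $T$ successive batches of at most $s$. Keep only the running sum, with $O(\log n)$ bits of precision. This takes at most $4DT\le p$ passes, and fails with probability $O(n^{-3})$.

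Otherwise, consider the circuit that draws its own hash function, evaluates the first block, divides the result by $t$, and caps it at $1$. The true value of that block is at most $n$ and has mean $\Phi_\tau/K'$. So the output has mean $\Phi_\tau/(K't)\pm O(n^{-3})$. Lemma~\ref{lem:mean} takes at most $8DT\le p$ passes, and gives $\Phi_\tau$ to within
\[
K't\Big(\frac{2\pi}{sT}+O(n^{-3})\Big)\le\delta K .
\]

In both cases the space is $\tO(s\Gamma/D^2)$. We have $DT\ge p/16$ and $D\ge\min\{p/16,\sqrt\Gamma\}$. Hence the space is
\[
\tO\Big(\frac\Gamma{D^2}+\frac\Gamma{\eps pD}\Big)=\tO\Big(1+\frac\Gamma{\eps p^2}+\frac{\sqrt\Gamma}{\eps p}\Big).\qedhere
\]
\end{proof}

\appendix

\section{Deferred proofs for the lower bound}\label{app:lb}

\begin{proof}[Proof of Lemma~\ref{lem:ds}]
Let $(X_j,Y_j)_{j\in[n]}$ be drawn from $\mu^n$. For each $i$, and each value of $(X_{<i},Y_{>i})$, define a protocol as follows. The players put their inputs in coordinate $i$. Alice prepares $X_{>i}$ in superposition, with amplitudes equal to the square roots of its probabilities given $Y_{>i}$. Bob prepares $Y_{<i}$ given $X_{<i}$ in the same way. They run $\Pi$, using these registers only as controls.

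To compute the average cost of these protocols, define an experiment $\mathcal E_i$ for $0\le i\le n$. In it, $X_{\le i}$ and $Y_{>i}$ are drawn classically. Alice prepares $X_{>i}$ and Bob prepares $Y_{\le i}$ in superposition as above, and they run $\Pi$. Given the classical values, the state is pure. Fix a message $\M$, and let $h_i$ be the expectation of $\h(\M|\A)$ in $\mathcal E_i$. The expectation of $\h(\M|\B)$ in $\mathcal E_i$ is then $-h_i$.

Consider the protocol for coordinate $i$. The state of $\A\M$ averaged over $Y_i$ given $X_i$ is the same as in $\mathcal E_i$, because $Y_i$ is only a control on Bob's side. Likewise, the state of $\M\B$ averaged over $X_i$ given $Y_i$ is the same as in $\mathcal E_{i-1}$. So the expected contribution of $\M$ to the information cost is $h_i-h_{i-1}$. The sum over $i$ is $h_n-h_0\le2\ln\dim\M$.

Summing over the messages, we find that some choice of $i$ and $(X_{<i},Y_{>i})$ has cost at most $2C\ln2/n\le2C/n$.
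\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let the protocol send $C\ge1$ qubits. Insert $E_y$ in the middle of its doubled run. The result is $2^C$ times a one-way family. By~\eqref{eq:fact}, $\acc(x,y)=2^C\langle u_x,v_y\rangle$ for some vectors of norm at most $1$. This factorization is known~\cite{ls}.

Let $N=100nm\le n^3$. Let $f$ be uniform among the vectors with $w$ entries in $\{\pm m\}$ and $n-w$ entries in $\{\pm1\}$. Let $x$ be uniform in $\{0,\dots,N-1\}^n$, and let $y=x-f\bmod N$. Denote by $a(w)$ the resulting acceptance probability. Except with probability $1/100$, we have $x-y=f$ over the integers. Hence $a(K-1)\le1/3+1/100$ and $a(K)\ge2/3-1/100$.

Consider the polynomial $P(z)=\sum_w\binom nwz^w(1-z)^{n-w}a(w)$. Expanding $u$ and $v$ in the characters of $\mathbb Z_N^n$ gives
\[
P(z)=2^C\sum_\xi\langle\hat u(\xi),\hat v(\xi)\rangle\prod_{i=1}^n\big((1-z)\cos\xi_i+z\cos m\xi_i\big),
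\]
where each $\xi_i$ ranges over the multiples of $2\pi/N$ in $[0,2\pi)$.

We claim that every factor has modulus at most $1$ for complex $|z|\le1/m^2$. Since $m$ is odd, adding $\pi$ to $\xi_i$ only changes the sign of the factor, so we may assume $\cos\xi_i\ge0$. Both $1-\cos\xi_i$ and $1-\cos m\xi_i$ lie in $[0,m^2(1-\cos\xi_i)]$. The modulus is thus at most $\cos\xi_i+|z|m^2(1-\cos\xi_i)\le1$, as claimed. By Cauchy--Schwarz and Parseval, $|P(z)|\le2^C$ on this disc.

Write the Newton expansion $a(w)=\sum_{j=0}^n\binom wjd_j$. Then $P(z)=\sum_j\binom njd_jz^j$, and Cauchy's estimate gives $\binom nj|d_j|\le2^Cm^{2j}$. For integers $0\le w\le H=\lfloor n/(2m^2)\rfloor$, it follows that
\[
\binom wj|d_j|\le2^C\Big(\frac{wm^2}n\Big)^j\le2^{C-j}.
\]
The terms with $j\le C+5$ therefore form a polynomial in $w$ that is within $1/32$ of $a$ on $\{0,\dots,H\}$. Since $K\le H/2$ and $1/3+1/100+1/32<0.4$, Proposition~\ref{prop:nw} gives $C+5=\Omega(\sqrt{KH})=\Omega(\sqrt{nK}/m)$.
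\end{proof}

\section{Deferred proofs for the algorithm}\label{app:algo}

\begin{proof}[Proof of Fact~\ref{fact:valid}]
There are at most $F_k/\tau^k\le K$ large items. If $k\le2$, an item with $f_i\ne0$ has weight at most $|f_i|^k/\tau^k$, so the total weight is at most $K$. If $k>2$, H\"older's inequality and $K\ge1/\eps$ bound the total weight by
\[
F_2/\tau^2\le n^{1-2/k}(F_k/\tau^k)^{2/k}\le K(n/K)^{1-2/k}\le K\Gamma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:list}]
Let $g$ be the restriction of $f$ to the set. It has at most $W$ large coordinates, and the others have squared norm at most $W\tau^2$. The first pass computes the sketch of Proposition~\ref{prop:cs}, which estimates all coordinates to within $\tau/4$.

Select the indices whose estimate is at least $3\tau/4$ in absolute value. They include all the large items. Each has weight at least $1/4$, so there are at most $4W$ of them. We never select more than $4W$ indices, so that the space bound holds on every input. The second pass computes $g_i$ for each selected $i$.
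\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Consider $t$-wise independent variables in $[0,1]$ whose sum has mean at most $1$. If their sum is at least $t$, their $t$-th elementary symmetric polynomial is at least $1$. That polynomial has mean at most $1/t!$, so this event has probability at most $1/t!$~\cite{sss}.

Apply this bound to the number of large items in each block, and to the weight of each cell. There are polynomially many blocks and cells. With probability $1-n^{-4}$, every block has fewer than $t$ large items and every cell has weight less than $t$. In particular, every block has value at most $t$. Draw one seed for Fact~\ref{fact:list} with $W=t$. With probability $1-n^{-4}$, it is correct for all cells at once. We assume both events from now on.

Call a cell \emph{marked} if it contains a large item. Given the index of a cell in superposition, two linear passes of polylogarithmic width decide whether it is marked, and two more erase the workspace. One Grover iteration thus has depth $4$.

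Split the cells of the block into $\Gamma'/D^2$ groups of $D^2$ cells, and add $D^2$ empty cells to each group. In a group that has a marked cell, the marked fraction $\sin^2\theta$ lies in $[1/(2D^2),1/2]$, so $\sin2\theta\ge1/D$. By Proposition~\ref{prop:search}, one search in that group returns any given marked cell with probability at least $1/(4t)$.

Run $O(t\log n)$ independent searches in every group, all in parallel. With probability $1-n^{-4}$, every marked cell of the block is returned at least once. Two last passes list the large items of the returned cells with their frequencies. The output is the sum of $\varphi(f_i/\tau)$ over the distinct items listed. No intermediate measurement is needed, the depth is $4(D-1)+2$, and the width is $\tO(\Gamma/D^2)$.
\end{proof}

\end{document}
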